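\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{example}{Example}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\uH}{\underline{H}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Soergel's conjecture in characteristic zero]{Quantum Cartan matrices, affine permutations and counterexamples to Soergel's conjecture in characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Soergel's conjecture predicts that the indecomposable Soergel bimodules of a reflection faithful complex representation categorify the Kazhdan--Lusztig basis. Elias and Williamson proved it for real representations with a positivity property. We show that it is false without such a hypothesis. Let $V_q$ be Elias's deformation of the reflection representation of the affine symmetric group, where $q\in\C^\times$ is not a root of unity. We prove that the conjecture holds for $V_q$ in all ranks if and only if $q$ is transcendental or has a positive real Galois conjugate. For instance, it fails in type $\widetilde A_{12}$ for $q=-2$.
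\end{abstract}
\maketitle

\section{Introduction}

The Hecke algebra of a Coxeter group $W$ has a distinguished basis, discovered by Kazhdan and Lusztig \cite{KL79}. For Weyl groups this basis records the intersection cohomology of Schubert varieties. Soergel found an algebraic substitute for the geometry \cite{So92,So07}. Starting from a reflection faithful representation $V$ of $W$, he constructed a monoidal category of bimodules over the ring of polynomial functions on $V$ whose split Grothendieck ring is the Hecke algebra. He conjectured that, at least over the complex numbers, the indecomposable bimodules correspond to the Kazhdan--Lusztig basis \cite[Vermutung 1.13]{So07}.

Elias and Williamson \cite{EW14} proved this for every Coxeter group and a suitable real representation, and thereby established the positivity of all Kazhdan--Lusztig polynomials. Their Hodge theoretic proof requires a notion of positivity for roots and coroots (see \cite{Ri19} and Theorem~\ref{thmEW} below). However, an infinite Coxeter group may have continuous families of reflection faithful representations, and most members of such a family have no positivity property. The choice of $V$ is known to be immaterial in several situations. Examples are the pairs of representations compared by Libedinsky \cite{Li08}, the dihedral groups \cite{So07,El16} and the universal Coxeter groups \cite{EL17}. To our knowledge, the conjecture for an arbitrary reflection faithful complex representation has remained open.

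A basic family of this kind occurs in affine type $A$. Elias \cite{El17} introduced a deformation of the affine Cartan matrix in order to relate singular Soergel bimodules to representations of quantum groups. It defines a representation $V_q$ of the affine symmetric group, which is reflection faithful whenever $q$ is not a root of unity. Soergel's conjecture therefore predicts that, just as for quantum groups, the only special parameters are roots of unity.

In this article we disprove the prediction and determine all parameters which are special in some rank. If $q$ is not a root of unity but is a root of a non-zero polynomial $f$ with non-negative integer coefficients, then the conjecture fails for $V_q$ in type $\widetilde A_{n-1}$ for all $n\geq 5f(1)-2$ (see Theorem~\ref{main}(1)). Conversely, if there is no such polynomial, then it holds in all ranks (see Theorem~\ref{main}(2)). Already in type $\widetilde A_{12}$ there are infinitely many counterexamples, among them the representation $V_{-2}$, which is defined over $\mathbb Q$ (see Theorem~\ref{main}(3)).

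The closest earlier work concerns positive characteristic, where the analogue of the conjecture is known to fail. The first examples in type $A$ are due to Braden \cite[Appendix]{Wi12}. They were followed by unpublished examples of Polo (reported in \cite{Wi17}) and by Williamson's torsion explosion theorem \cite{Wi17}. We use the strategy of Williamson and of He and Williamson \cite{Wi17,HW18}: one arranges that an intersection form is a $1\times1$ matrix and evaluates its entry with Demazure operators. The new ingredient is a family of words in the affine symmetric group in which pairs of strands wind around the cylinder a prescribed number of times. Each winding contributes a factor $q$, and the entry turns out to be $\pm f(q)$. We also mention that the dependence on parameters has been studied for quiver Hecke algebras by Kashiwara \cite{Ka12}.

\textit{Plan of the article:} Section~\ref{sec2} fixes the notation for affine permutations and introduces the representations $V_q$. Section~\ref{sec3} states the results on Soergel bimodules that we use and derives a criterion for direct summands. The main theorem is formulated in Section~\ref{sec4}, where we also reduce it to its first part. In Section~\ref{sec5} we attach a word to a polynomial and prove a rigidity property of its subexpressions. The corresponding bimodule is studied in Section~\ref{sec6}, which completes the proof. An elementary lemma on algebraic numbers is proved in Section~\ref{sec7}.

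\section{Preliminaries}\label{sec2}

\subsection{} We write $\Z_+$ for the set of non-negative integers and $\Z_+[t]$ for the set of polynomials with coefficients in $\Z_+$. Let $(W,S)$ be a Coxeter system with length function $\ell$ and Bruhat order $\leq$. For $I\subseteq S$ let $W_I$ be the subgroup generated by $I$. If it is finite, its longest element is denoted by $w_I$. A finite-dimensional representation $V$ of $W$ is \textit{reflection faithful} if it is faithful and the elements of $W$ whose fixed space has codimension one are exactly the conjugates of the elements of $S$.

\subsection{} From now on $n\geq3$ and $W=W_n$ is the affine symmetric group. It consists of the bijections $w:\Z\to\Z$ such that
$$w(p+n)=w(p)+n\ \text{ for all } p\in\Z,\qquad \sum_{p=1}^n (w(p)-p)=0.$$
For $p\in\Z$ let $s_p=s_{p+n}$ be the element which exchanges $p+rn$ and $p+1+rn$ for all $r\in\Z$ and fixes the other integers. Then $W$ is a Coxeter group of type $\widetilde A_{n-1}$ with $S=\{s_1,\dots,s_n\}$, and
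\begin{equation}\label{ascent}
ws_p>w\iff w(p)<w(p+1).
\end{equation}
The reflections of $W$ are the elements which, for some $a\not\equiv b \bmod n$, exchange $a+rn$ and $b+rn$ for all $r$ and fix the other integers.

We picture $w$ as an arrangement in which the \textit{position} $p$ carries the \textit{label} $w(p)$. Right multiplication by $s_p$ exchanges the labels in the positions $p+rn$ and $p+1+rn$ for all $r$.

\subsection{}\label{Vq} Let $q\in\C^\times$ be a number which is not a root of unity. Let $x_1,\dots,x_n$ be the coordinate functions on $V_q=\C^n$, and define $x_i$ for all $i\in\Z$ by $x_{i-n}=qx_i$. The rule $w(x_i)=x_{w(i)}$ defines an action of $W$ on $V_q^*$ and hence on $V_q$. Let $\xi_1,\dots,\xi_n$ be the standard basis of $V_q$ and put $\xi_{i-n}=q^{-1}\xi_i$. Then $w(\xi_i)=\xi_{w(i)}$ and
$$s_i(g)=g-\langle g,\alpha_i^\vee\rangle\alpha_i\quad (g\in V_q^*),\qquad \alpha_i=x_i-x_{i+1},\quad \alpha_i^\vee=\xi_i-\xi_{i+1}.$$
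The matrix $(\langle\alpha_j,\alpha_i^\vee\rangle)_{1\leq i,j\leq n}$ is the Cartan matrix of type $\widetilde A_{n-1}$ with its two off-diagonal corner entries replaced by $-q$ and $-q^{-1}$. Up to rescaling the roots it is the matrix of \cite{El17}, whose parameter is a square root of $q^{\pm1}$.

\begin{lem}
The representation $V_q$ is reflection faithful.
\end{lem}
\begin{proof}
An element $w$ has fixed spaces of the same dimension in $V_q$ and $V_q^*$, so we work with the latter. Let $c$ be a cycle of length $d$ of the permutation of $\Z/n\Z$ induced by $w$. There is an integer $r_c$ such that $w^d(i)=i+r_cn$ for all $i$ with residue in $c$, and $\sum_c r_c=0$. The element $w$ permutes the lines $\C x_i$, $i\in c$, cyclically, and $w^d$ acts on them by $q^{-r_c}$. Hence the dimension of the fixed space of $w$ is the number of cycles with $r_c=0$.

This number equals $n$ only for $w=1$. Since it is impossible that exactly one $r_c$ is non-zero, it equals $n-1$ precisely when there are $n-1$ cycles and all $r_c$ vanish. This means that $w$ is a reflection.
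\end{proof}

\begin{rem}
Let $V$ be any reflection faithful complex representation of $W$, and choose a root and a coroot for each simple reflection. The Coxeter relations force the Cartan entries to vanish for non-adjacent nodes and to have product one for adjacent nodes. After rescaling, the Cartan matrix is therefore of the above form for some $q\in\C^\times$, and its determinant is $2-q-q^{-1}$. If $q\neq1$, it follows that $V$ is the sum of $V_q$ and a trivial representation, and $q$ is not a root of unity since $V$ is faithful.
\end{rem}

\subsection{}\label{V1} For $q=1$ we use a different definition. Let $V_1$ be the Cartan subalgebra, of dimension $n+1$, of the affine Kac--Moody algebra of type $A_{n-1}^{(1)}$. It has linearly independent simple roots $\alpha_0,\dots,\alpha_{n-1}$ and linearly independent simple coroots, and it is reflection faithful by \cite[Proposition 2.1]{So07}. Put $\delta=\alpha_0+\dots+\alpha_{n-1}$. Define $x_1,\dots,x_n\in V_1^*$ by $x_i-x_{i+1}=\alpha_i$ for $1\leq i<n$ and $x_1+\dots+x_n=0$, and extend by $x_{i-n}=x_i+\delta$.

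If we set $\delta=0$ in the situation of Section~\ref{Vq}, then in both cases
\begin{equation}\label{common}
w(x_i)=x_{w(i)},\qquad w(\delta)=\delta,\qquad x_{i-n}=qx_i+\delta,\qquad \alpha_i=x_i-x_{i+1}\neq0
\end{equation}
for all $w\in W$ and $i\in\Z$.

Let $V$ be one of these representations. Let $R$ be the ring of polynomial functions on $V$, graded by $\deg V^*=2$. We write $R^s$ and $R^I$ for the invariants of $s\in S$ and of $W_I$. The Demazure operators
$$\partial_i(g)=\frac{g-s_i(g)}{x_i-x_{i+1}},\qquad g\in R,$$
are $R^{s_i}$-linear, and those attached to non-adjacent nodes commute. For $1\leq i<n$, identities between these operators and the elements $x_1,\dots,x_n,\delta$ may be checked by treating the latter as independent variables.

\section{Hecke algebras, Soergel bimodules and direct summands}\label{sec3}

\subsection{} The Hecke algebra $\mathcal H$ of $W$ has a $\Z[v^{\pm1}]$-basis $H_w$, $w\in W$. With $\uH_s=H_s+v$ we have
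\begin{equation}\label{hecke}
H_w\uH_s=\begin{cases}H_{ws}+vH_w,&\text{if } ws>w,\\ H_{ws}+v^{-1}H_w,&\text{if } ws<w.\end{cases}
\end{equation}
The bar involution is the ring automorphism of $\mathcal H$ which inverts $v$ and fixes every $\uH_s$. The Kazhdan--Lusztig basis element $\uH_w$ is the unique bar invariant element of $H_w+\sum_{y<w}v\Z[v]H_y$. If $W_I$ is finite, then
\begin{equation}\label{longest}
\uH_{w_I}=\sum_{g\in W_I}v^{\ell(w_I)-\ell(g)}H_g,\qquad \uH_s\uH_{w_I}=(v+v^{-1})\uH_{w_I}\quad (s\in I).
\end{equation}

\subsection{} All bimodules are graded, and the shift is given by $M(i)^j=M^{i+j}$. By a morphism we mean a bimodule map of degree zero, while $\Hom^\bullet$ denotes the graded space of bimodule maps of all degrees. For $w\in W$ let $R_w$ be the left module $R$ with the right action $g\cdot h=g\,w(h)$. We identify $R_w\otimes_RR_{w'}$ with $R_{ww'}$ via $g\otimes h\mapsto g\,w(h)$, and we set
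$$\Delta_w=R_w(-\ell(w)),\qquad \nabla_w=R_w(\ell(w)),\qquad B_s=R\otimes_{R^s}R(1).$$
For a word $\mathbf t=(t_1,\dots,t_N)$ in $S$ put
$$B_{\mathbf t}=B_{t_1}\otimes_R\cdots\otimes_RB_{t_N},\qquad \uH_{\mathbf t}=\uH_{t_1}\cdots\uH_{t_N}.$$
A \textit{Soergel bimodule} is a finite direct sum of shifts of direct summands of the bimodules $B_{\mathbf t}$. Soergel bimodules are free as left and as right modules, and they satisfy the Krull--Schmidt theorem.

The first four parts of the next theorem are due to Soergel \cite[Satz 1.10, Satz 5.15 and \S6]{So07}. For the last part see \cite[\S7]{Wi11}.

\begin{thm}\label{thmS}
Let $V$ be a reflection faithful complex representation.
\begin{enumerate}
\item There is a ring isomorphism $\ch$ from the split Grothendieck ring of Soergel bimodules onto $\mathcal H$ such that $\ch B_s=\uH_s$ and $\ch B(1)=v\ch B$.
\item There are indecomposable Soergel bimodules $B_w$, $w\in W$, such that each indecomposable one is isomorphic to exactly one $B_w(i)$. The element $\ch B_w$ is bar invariant and lies in $H_w+\sum_{y<w}\Z[v^{\pm1}]H_y$. There are an injective morphism $\iota_w:\Delta_w\to B_w$ and a surjective morphism $\pi_w:B_w\to\nabla_w$, and $\pi_w\iota_w\neq0$.
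\item Let $B$ be a Soergel bimodule. Every morphism $\Delta_w\to B$ factors through $\iota_w$, and every morphism $B\to\nabla_w$ factors through $\pi_w$.
\item Suppose that $\ch B=\sum_wh_wH_w$ is bar invariant. Then $\Hom^\bullet(\Delta_w,B)$ and $\Hom^\bullet(B,\nabla_w)$ are graded free $R$-modules. In both, the number of basis elements of degree $i$ is the coefficient of $v^i$ in $h_w$.
\item If $W_I$ is finite, then $B_{w_I}\cong R\otimes_{R^I}R(\ell(w_I))$ and $\ch B_{w_I}=\uH_{w_I}$.\qed
\end{enumerate}
\end{thm}

Parts (3) and (4) both come from Soergel's formula for the graded rank of Hom spaces. For (3) one uses that the cokernel of $\iota_w$ has a $\Delta$-flag, that the kernel of $\pi_w$ has a $\nabla$-flag, and that the formula is additive in such flags.

\subsection{}\label{positive} We say that \textit{Soergel's conjecture holds for $V$} if $\ch B_w=\uH_w$ for all $w\in W$. The theorem of Elias and Williamson reads as follows.

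\begin{thm}\label{thmEW}
Let $U$ be a reflection faithful real representation. Suppose that there are linearly independent $\alpha_s\in U^*$ and linearly independent $\alpha^\vee_s\in U$, $s\in S$, such that $s(g)=g-\langle g,\alpha_s^\vee\rangle\alpha_s$ for $g\in U^*$. Suppose also that, whenever $ws>w$, the vectors $w(\alpha_s)$ and $w(\alpha_s^\vee)$ are non-negative linear combinations of the $\alpha_t$ and of the $\alpha_t^\vee$ respectively. Then Soergel's conjecture holds for $U\otimes_{\mathbb R}\C$.\qed
\end{thm}

In \cite{EW14} the theorem is stated for a representation with symmetric Cartan matrix, which for our group is the real form of $V_1$. The proof uses only that $U$ is reflection faithful and that there is $\rho\in U^*$ with
$$\langle w(\rho),\alpha_s^\vee\rangle>0\iff sw>w.$$
Under the above hypotheses any $\rho$ which is positive on the simple coroots has this property. We refer to \cite{Ri19} for an account which does not assume a symmetric Cartan matrix. The passage from $\mathbb R$ to $\C$ is harmless, because a Soergel bimodule with character $\uH_w$ has only scalar endomorphisms of degree zero.

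Our counterexamples use Theorem~\ref{thmEW} only for $V_1$. The general case enters only through the next statement.

\begin{prop}
If $q$ is real and positive, then Soergel's conjecture holds for $V_q$.
\end{prop}
\begin{proof}
We may assume $q\neq1$, and we take for $U$ the real span of $\xi_1,\dots,\xi_n$. We have
$$\alpha_1+\dots+\alpha_n=(1-q^{-1})x_1,\qquad \alpha^\vee_1+\dots+\alpha^\vee_n=(1-q)\xi_1.$$
Hence $\alpha_1,\dots,\alpha_n$ span $U^*$ and $\alpha_1^\vee,\dots,\alpha_n^\vee$ span $U$, so both families are bases. If $ws_i>w$, then \eqref{ascent} gives
$$w(\alpha_i)=\alpha_{w(i)}+\alpha_{w(i)+1}+\dots+\alpha_{w(i+1)-1}.$$
Since $\alpha_{j-n}=q\alpha_j$, each summand is a positive multiple of one of $\alpha_1,\dots,\alpha_n$. The same argument applies to the coroots. By Lemma~\ref{Vq} all hypotheses of Theorem~\ref{thmEW} are satisfied.
\end{proof}

\subsection{}\label{criterion} The multiplicity of an indecomposable summand is the rank of an intersection form; see for instance \cite{JMW14,EW14}. We need only the following special case of this principle.

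\begin{lem}
Let $B$ be a Soergel bimodule and $y\in W$. Assume that $\ch B$ is bar invariant and that the coefficient of $H_y$ in $\ch B$ lies in $1+v\Z[v]$. Let $\iota:\Delta_y\to B$ and $\pi:B\to\nabla_y$ be non-zero morphisms. Then $B_y$ is a direct summand of $B$ if and only if $\pi\iota\neq0$.
\end{lem}
\begin{proof}
By Theorem~\ref{thmS}(4), every morphism $\Delta_y\to B$ is a multiple of $\iota$ and every morphism $B\to\nabla_y$ is a multiple of $\pi$. If $B_y$ is a direct summand of $B$, then the non-zero morphism $\pi_y\iota_y$ factors through $B$. It is thus a multiple of $\pi\iota$, and so $\pi\iota\neq0$.

Conversely, let $\pi\iota\neq0$. By Theorem~\ref{thmS}(3) there are morphisms $a:B_y\to B$ and $b:B\to B_y$ with $\iota=a\iota_y$ and $\pi=\pi_yb$. By parts (2) and (4) of the same theorem, $ba\iota_y=c\,\iota_y$ for a scalar $c$. We have $c\neq0$, since $\pi\iota=c\,\pi_y\iota_y$. Hence $ba$ is not nilpotent. As $B_y$ is indecomposable, Fitting's lemma shows that $ba$ is an automorphism, so $B_y$ is a direct summand of $B$.
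\end{proof}

\section{The main results}\label{sec4}

\subsection{} Recall that for each $n\geq3$ we have a representation $V_q$ of $W_n$.

\begin{thm}\label{main}
In the following statements $q\in\C^\times$ is not a root of unity, so that $V_q$ is reflection faithful.
\begin{enumerate}
\item Let $f\in\Z_+[t]$ be a non-zero polynomial with $f(q)=0$. Then Soergel's conjecture fails for the representation $V_q$ of $W_n$ for every $n\geq 5f(1)-2$.
\item The following conditions are equivalent:
\begin{enumerate}
\item Soergel's conjecture holds for the representation $V_q$ of $W_n$ for all $n\geq3$;
\item $q$ is not a root of a non-zero polynomial in $\Z_+[t]$;
\item $q$ is transcendental, or $q$ is algebraic and has a positive real Galois conjugate.
\end{enumerate}
\item For each $n\geq13$ the conjecture fails for infinitely many $q$, including $q=-2$. For each $n\geq23$ it fails for a dense subset of the unit circle. The set of $q$ for which it fails for some $n$ is dense in $\C$.
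\end{enumerate}
\end{thm}

Parts (2) and (3) are deduced from part (1) in Section~\ref{reduction}, and the proof of part (1) is completed in Section~\ref{finish}. It proceeds as follows. From $f$ we construct an element $y\in W$ and a Soergel bimodule $B$ whose character does not depend on $q$. We show that Lemma~\ref{criterion} applies to them and that the resulting composition
$$\Delta_y\longrightarrow B\longrightarrow\nabla_y$$
is $f(q)$ times a non-zero morphism. Since $f(1)\neq0$, the bimodule $B_y$ is a summand of $B$ for $V_1$, where the conjecture is known. At a root of $f$ this summand disappears, although the character of $B$ is unchanged.

\begin{rem}
\begin{enumerate}
\item For a rational number $q\neq0,\pm1$, the conjecture holds in all ranks exactly when $q>0$. In particular, the positivity hypothesis in Theorem~\ref{thmEW} cannot be omitted, even for representations defined over $\mathbb Q$.
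\item We do not determine the set of exceptional parameters for an individual $n$, and we do not claim that $13$ is the smallest $n$ for which it is non-empty.
\end{enumerate}
\end{rem}

\begin{example}
The number $q=-1+\sqrt{-1}$ is a root of $t^2+2t+2$, so the conjecture fails for $V_q$ when $n\geq23$. The negative number $q=1-\sqrt2$ is conjugate to $1+\sqrt2$, so in this case it holds for all $n$.
\end{example}

\subsection{}\label{reduction} We now assume part (1) of Theorem~\ref{main} and prove the other two parts. The following fact is known (see \cite{Du07}), and we include a proof in Section~\ref{sec7}.

\begin{lem}
A non-zero algebraic number which has no positive real Galois conjugate is a root of a non-zero polynomial in $\Z_+[t]$.
\end{lem}

In part (2), condition (a) implies (b) by part (1), and (b) implies (c) by the lemma. Assume (c). Then there is a field automorphism $\sigma$ of $\C$ such that $\sigma(q)$ is real and positive. Applying $\sigma$ to the coefficients of polynomials in $x_1,\dots,x_n$ gives a $W$-equivariant isomorphism between the graded rings $R$ attached to $V_q$ and $V_{\sigma(q)}$. It identifies the two categories of Soergel bimodules and preserves characters. Thus (a) follows from Proposition~\ref{positive}.

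For part (3), the roots of $t^m+2$ have absolute value $2^{1/m}$, so they are not roots of unity. Part (1) applies to them for $n\geq13$ and all $m\geq1$. The roots of $2t^{2m}+t^m+2$ are the $m$-th roots of $(-1\pm\sqrt{-15})/4$. They have absolute value one and are not algebraic integers, and as $m$ varies they form a dense subset of the unit circle. Part (1) applies to them for $n\geq23$. Finally, the non-real elements of $\mathbb Q(\sqrt{-1})$ other than $\pm\sqrt{-1}$ are dense in $\C$, are not roots of unity, and violate (c).

\section{The word attached to a polynomial}\label{sec5}

In this section and the next we fix
$$f=t^{m_1}+\dots+t^{m_k},\qquad 0=m_1\leq m_2\leq\dots\leq m_k,\qquad k\geq2,$$
and an integer $n\geq 5k-2$.

\subsection{} We divide $\{1,\dots,n\}$ into the intervals
$$E_j=\{4j-3,4j-2\}\ \ (1\leq j\leq k),\qquad F_j=\{4j-1,4j\}\ \ (1\leq j<k),$$
$$F_k=\{4k-1,4k,\dots,5k-2\},$$
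and the singletons $\{a\}$ with $5k-2<a\leq n$. Note that $F_k$ has $k$ elements. These sets and their translates by multiples of $n$ are called \textit{blocks}. Let $I$ be the set of all $s_i$ such that $i$ and $i+1$ lie in the same block. The group $W_I$ is finite and maps every block to itself.

An arrangement $w\in W$ is \textit{tidy} if the labels of each block occupy consecutive positions and appear in increasing order. We shall build a word $\mathbf t=(s_{p_1},\dots,s_{p_N})$, with $p_r\in\Z$, together with marks $\varepsilon=(\varepsilon_1,\dots,\varepsilon_N)\in\{0,1\}^N$. For $e\in\{0,1\}^N$ we put
$$w_r(e)=s_{p_1}^{e_1}\cdots s_{p_r}^{e_r},\qquad z_r=w_r(\varepsilon),\qquad z=z_N.$$
We call $z_r$ the current arrangement at time $r$. We start with the empty word and $z_0=1$, and we use two operations.

\begin{defn}
Suppose that the current arrangement is tidy, that a block $X$ stands immediately to the left of a block $Y$, and that $X$ is not a translate of $Y$.
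\begin{enumerate}
\item The \textit{contact} $X\,|\,Y$ appends the letter $s_p$ with mark $0$, where $p$ is the last position occupied by $X$. The current arrangement does not change.
\item The \textit{crossing} $X\times Y$ appends $|X||Y|$ letters with mark $1$. They move the first label of $Y$ to the left past all labels of $X$, then the second label of $Y$, and so on. For each of these letters $s_p$ we choose the index $p$ so that the positions $p$ and $p+1$ carry the labels of $X$ and $Y$ which are being exchanged.
\end{enumerate}
In both cases we call $X$ the left block and $Y$ the right block of the operation.
\end{defn}

A crossing exchanges $X+rn$ and $Y+rn$ for all $r$ simultaneously, and the resulting arrangement is tidy again.

\subsection{}\label{program} The marked word is constructed in four steps.

\textit{Step 1.} Perform the contacts $E_j\,|\,F_j$ for $j=1,\dots,k$.

\textit{Step 2.} As long as some $F_i$ stands immediately to the left of some $E_j$, perform the crossing $F_i\times E_j$. Here necessarily $i<j$. At the end the positions $1,\dots,5k-2$ carry the blocks
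$$E_1,\dots,E_k,F_1,\dots,F_k.$$

\textit{Step 3.} For $j=k-1,k-2,\dots,1$ do the following. Move $F_j$ to the right by crossings until it stands immediately to the left of $F_k$, and then perform the contact $F_j\,|\,F_k$. The blocks crossed in round $j$ are the $F_i$ with $j<i<k$.

\textit{Step 4.} For $j=2,3,\dots,k$ do the following. Let $X$ be the block immediately to the left of $E_j$. If $X\neq E_1-m_jn$, perform the crossings
\begin{equation}\label{train}
X\times E_j,\quad X\times E_{j+1},\quad\dots,\quad X\times E_k
\end{equation}
and repeat with the new left neighbour of $E_j$. Once $X=E_1-m_jn$, perform the contact $X\,|\,E_j$ and pass to the next value of $j$.

Let us check that Step 4 is well defined. In round $j$ we call $E_j,\dots,E_k$ and their translates the moving blocks, and we call all other blocks resting. The blocks $E_j,\dots,E_k$ stand next to each other in this order, both at the start of the round and after each sequence \eqref{train}. As resting blocks exist, the left neighbour $X$ of $E_j$ is resting. At the start of the round $E_1-m_jn$ lies to the left of $E_j$. This is clear for $j=2$, and for $j>2$ it follows from the preceding round and $m_j\geq m_{j-1}$. The sequence \eqref{train} preserves the relative order of the resting blocks, and it lowers the number of resting blocks between $E_1-m_jn$ and $E_j$ by one. Hence the round terminates.

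The total number of contacts is
$$K=k+(k-1)+(k-1)=3k-2.$$

\begin{example}
Let $f=2+t$ and $n=13$, so that $k=3$ and $(m_1,m_2,m_3)=(0,0,1)$. The blocks are
$$E_1=\{1,2\},\ \ F_1=\{3,4\},\ \ E_2=\{5,6\},\ \ F_2=\{7,8\},\ \ E_3=\{9,10\},\ \ F_3=\{11,12,13\}.$$
Step 1 gives the letters $s_2,s_6,s_{10}$. Step 2 consists of $F_1\times E_2$, $F_2\times E_3$ and $F_1\times E_3$. Step 3 consists of $F_2\,|\,F_3$, $F_1\times F_2$ and $F_1\,|\,F_3$. Step 4 begins with $E_1\,|\,E_2$. Then $E_3$ crosses
$$E_2,\quad E_1,\quad F_3-13,\quad F_1-13,\quad F_2-13,\quad E_2-13$$
and makes contact with $E_1-13$. The word has $49$ letters, of which $7$ have mark $0$.
\end{example}

\subsection{}\label{extremal} A label $a$ is \textit{left extremal at time $r$} if no subexpression takes it further to the left than $\varepsilon$ does, that is,
$$w_r(e)^{-1}(a)\geq z_r^{-1}(a)\quad\text{for all } e\in\{0,1\}^N.$$
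It is \textit{right extremal} if the opposite inequality holds for all $e$. A block is left or right extremal if all its labels are. At time $0$ every block has both properties.

\begin{lem}
A left extremal block remains left extremal throughout an operation, unless it is a translate of the left block of a crossing or of the right block of a contact. A right extremal block remains right extremal throughout an operation, unless it is a translate of the right block of a crossing or of the left block of a contact. Here every block counts as a translate of itself.
\end{lem}
\begin{proof}
Let $s_p$ be the $r$-th letter. The function $\theta(i)=\min\{i,s_p(i)\}$ is weakly increasing on $\Z$. If $a$ is left extremal at time $r-1$, then for every $e$ we have
$$w_r(e)^{-1}(a)\geq\theta\big(w_{r-1}(e)^{-1}(a)\big)\geq\theta\big(z_{r-1}^{-1}(a)\big).$$
The right-hand side equals $z_r^{-1}(a)$ with two exceptions. The first is that $\varepsilon_r=1$ and $z_{r-1}^{-1}(a)\equiv p\bmod n$. The second is that $\varepsilon_r=0$ and $z_{r-1}^{-1}(a)\equiv p+1\bmod n$. Both are excluded by the hypothesis. The second statement follows in the same way from the function $\max\{i,s_p(i)\}$.
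\end{proof}

\subsection{}\label{rigid} The next result is the combinatorial heart of the proof. It plays the role of the uniqueness statement for subexpressions in \cite{Wi17}.

\begin{prop}
\begin{enumerate}
\item If $e\in\{0,1\}^N$ and $w_N(e)\in W_Iz$, then $e=\varepsilon$.
\item We have $z_{r-1}s_{p_r}>z_{r-1}$ for all $r$. In particular, $\ell(z)=N-K$.
\end{enumerate}
\end{prop}
\begin{proof}
We begin with the following observation.

\textit{Claim:} If the $r$-th letter belongs to an operation with left block $X$ and right block $Y$, then at time $r-1$ either $X$ is right extremal or $Y$ is left extremal.

\textit{Proof of the Claim:} We apply Lemma~\ref{extremal} to each step. In Step 1, the block $E_j$ has not taken part in any operation before the contact $E_j\,|\,F_j$, so it is right extremal at that moment.

Let $j\geq2$. Before its contact in Step 4, the block $E_j$ and its translates occur only as the left block of a contact, in Step 1, and as the right block of crossings, in Steps 2 and 4. Here we use that the block $X$ in \eqref{train} is resting. So $E_j$ is left extremal until just before that contact. This covers all letters of Steps 2 and 4.

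Let $j<k$. Before its contact in Step 3, the block $F_j$ and its translates occur only as the right block of a contact, in Step 1, and as the left block of crossings, in Steps 2 and 3. So $F_j$ is right extremal until just before that contact. This covers all letters of Step 3 and proves the claim.

\smallskip

Now suppose that $w_N(e)=gz$ with $g\in W_I$ and $e\neq\varepsilon$. Let $r$ be the largest index with $e_r\neq\varepsilon_r$, put $p=p_r$, and let $X,Y$ be as in the claim. Cancelling the common factors on the right gives $w_r(e)=gz_r$, and hence
$$w_{r-1}(e)=g\,z_{r-1}s_p.$$
Since $g$ preserves all blocks, we obtain
$$w_{r-1}(e)^{-1}(X)=s_p\big(z_{r-1}^{-1}(X)\big),\qquad w_{r-1}(e)^{-1}(Y)=s_p\big(z_{r-1}^{-1}(Y)\big).$$
As $X$ and $Y$ are not translates of each other, the only element of $z_{r-1}^{-1}(X)$ moved by $s_p$ is $p$, and the only element of $z_{r-1}^{-1}(Y)$ moved by $s_p$ is $p+1$. Thus in $w_{r-1}(e)$ the sum of the positions of $X$ is larger by one than in $z_{r-1}$, and the sum of the positions of $Y$ is smaller by one. So $X$ is not right extremal and $Y$ is not left extremal at time $r-1$. This contradicts the claim and proves (1).

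For (2), suppose that $z_{r-1}s_{p_r}<z_{r-1}$. By the exchange condition, $z_{r-1}s_{p_r}$ is obtained from the product $s_{p_1}^{\varepsilon_1}\cdots s_{p_{r-1}}^{\varepsilon_{r-1}}$ by deleting one factor with mark $1$. Change this mark to $0$, and change $\varepsilon_r$ to $1-\varepsilon_r$. We obtain $e\neq\varepsilon$ with $w_N(e)=z$, which contradicts (1).
\end{proof}

\section{The bimodule attached to a polynomial}\label{sec6}

We keep the notation of Section~\ref{sec5}. Let $V=V_q$, where either $q=1$ or $q$ is not a root of unity. In both cases $V$ is reflection faithful and satisfies \eqref{common}.

\subsection{}\label{character} Let $J$ be the set of all $s_p$ such that $z(p)$ and $z(p+1)$ lie in the same block. Since $z$ is tidy, we have $zJz^{-1}=I$ and $zs>z$ for all $s\in J$. Hence $W_IzW_J=W_Iz=zW_J$, and $z$ is the shortest element of this coset. It follows that
\begin{equation}\label{slide}
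H_z\uH_{w_J}=\uH_{w_I}H_z=\sum_{g\in W_I}v^{\ell(w_I)-\ell(g)}H_{gz}.
\end{equation}
Consider the word
$$\mathbf u=(s_{i_1},\dots,s_{i_K})=(s_1,s_3,\dots,s_{4k-3},\ s_{5k-3},s_{5k-4},\dots,s_{4k-1}).$$
It has $(2k-1)+(k-1)=K$ letters, and all of them lie in $I$. We define
$$y=w_Iz,\qquad B=B_{\mathbf u}\otimes_RB_{\mathbf t}\otimes_RB_{w_J}.$$
Then $\ell(y)=\ell(w_I)+\ell(z)$. By Theorem~\ref{thmS} we have $\ch B=\uH_{\mathbf u}\uH_{\mathbf t}\uH_{w_J}$. This element is bar invariant and does not depend on $q$.

\begin{lem}
The coefficient of $H_y$ in $\ch B$ is $(1+v^2)^K$.
\end{lem}
\begin{proof}
Repeated use of \eqref{hecke} gives
$$\uH_{\mathbf t}=\sum_{e\in\{0,1\}^N}v^{d(e)}H_{w_N(e)},$$
where each index $r$ with $e_r=0$ contributes $1$ to $d(e)$ if $w_{r-1}(e)s_{p_r}>w_{r-1}(e)$, and $-1$ otherwise. By Proposition~\ref{rigid}(2) we have $d(\varepsilon)=K$.

Left multiplication by $\uH_{\mathbf u}$ and right multiplication by $\uH_{w_J}$ preserve the span of the elements $H_w$ with $w$ in a given $(W_I,W_J)$-double coset. By Proposition~\ref{rigid}(1), only the term $e=\varepsilon$ contributes to the double coset of $y$. By \eqref{slide} and \eqref{longest} its contribution is
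$$v^K\uH_{\mathbf u}H_z\uH_{w_J}=v^K\uH_{\mathbf u}\uH_{w_I}H_z=v^K(v+v^{-1})^K\uH_{w_I}H_z.$$
The coefficient of $H_y$ in $\uH_{w_I}H_z$ is $1$, and the lemma follows.
\end{proof}

\subsection{}\label{morphisms} To the $r$-th letter of $\mathbf t$ we attach the non-zero linear form
$$z_{r-1}(\alpha_{p_r})=x_a-x_b,\qquad a=z_{r-1}(p_r),\quad b=z_{r-1}(p_r+1).$$
Let $D$ be the product of these forms over the letters with mark $1$, and let $T$ be the product over the letters with mark $0$. A crossing $X\times Y$ contributes $\prod_{a\in X,\,b\in Y}(x_a-x_b)$ to $D$. Hence $D$ is a non-zero element of $R^I$. Reading off the contacts from Section~\ref{program}, we find
\begin{equation}\label{T}
T=\prod_{j=1}^k(x_{4j-2}-x_{4j-1})\ \prod_{j=1}^{k-1}(x_{4j}-x_{4k-1})\ \prod_{j=2}^k(x_{2-m_jn}-x_{4j-3}).
\end{equation}
Put $\partial_{\mathbf u}=\partial_{i_1}\cdots\partial_{i_K}$. Since $T$ is a product of $K$ linear forms, $\partial_{\mathbf u}(T)$ is a complex number.

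\begin{prop}
There are non-zero morphisms $\iota:\Delta_y\to B$ and $\pi:B\to\nabla_y$ such that $\pi\iota\neq0$ if and only if $\partial_{\mathbf u}(T)\neq0$.
\end{prop}
\begin{proof}
We treat the three tensor factors of $B$ in turn.

\textit{The factor $B_{\mathbf t}$.} For $s=s_p$ and $c\in\{0,1\}$ there are morphisms
$$R_{s^c}(-1)\longrightarrow B_s\longrightarrow R_{s^c}(1),$$
given by $1\mapsto\frac12(\alpha_p\otimes1+(-1)^c\,1\otimes\alpha_p)$ and $g\otimes h\mapsto g\,s^c(h)$. That the first one is a bimodule map follows from $R=R^s\oplus R^s\alpha_p$. It is injective, the second one is surjective, and their composition is left multiplication by $\alpha_p$. We take the tensor product of these morphisms along $\mathbf t$, with $p=p_r$ and $c=\varepsilon_r$ in the $r$-th factor. All bimodules involved are free on either side, so we obtain an injection and a surjection
\begin{equation}\label{middle}
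R_z(-N)\longrightarrow B_{\mathbf t}\longrightarrow R_z(N)
\end{equation}
whose composition is left multiplication by $DT$.

Put $L=\ell(w_I)=\ell(w_J)$. Since $z(R^J)=R^I$, there is an isomorphism of bimodules
$$R_z\otimes_{R^J}R\longrightarrow R\otimes_{R^I}R_z,\qquad g\otimes h\mapsto g\otimes z(h).$$
We tensor \eqref{middle} with $B_{\mathbf u}$ on the left and with $B_{w_J}=R\otimes_{R^J}R(L)$ on the right. This gives an injection and a surjection
\begin{equation}\label{second}
B_{\mathbf u}\otimes_{R^I}R_z(L-N)\longrightarrow B\longrightarrow B_{\mathbf u}\otimes_{R^I}R_z(L+N)
\end{equation}
whose composition is $b\otimes h\mapsto (b\cdot DT)\otimes h$.

\textit{The factor $B_{\mathbf u}$.} Define $\eta:R(K)\to B_{\mathbf u}$ and $\tau:B_{\mathbf u}\to R(-K)$ by
$$\eta(g)=g\otimes1\otimes\dots\otimes1,\qquad \tau(g_0\otimes\dots\otimes g_K)=g_0\,\partial_{i_1}\big(g_1\,\partial_{i_2}(\cdots g_{K-1}\,\partial_{i_K}(g_K)\cdots)\big).$$
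All letters of $\mathbf u$ lie in $I$, so $\eta$ and $\tau$ are $(R,R^I)$-bimodule maps of degree zero. The map $\eta$ is split injective, with a left inverse given by multiplying the tensor factors. The map $\tau$ is surjective, because $\tau(g\otimes x_{i_1}\otimes\dots\otimes x_{i_K})=g$. Since $D\in R^I$, we have
$$\tau(\eta(g)\cdot DT)=g\,D\,\partial_{\mathbf u}(T).$$
We compose \eqref{second} with $\eta\otimes\mathrm{id}$ and $\tau\otimes\mathrm{id}$. Using $N-K=\ell(z)$ and Theorem~\ref{thmS}(5), we obtain an injection and a surjection
\begin{equation}\label{third}
B_{w_I}\otimes_R\Delta_z\longrightarrow B\longrightarrow B_{w_I}\otimes_R\nabla_z
\end{equation}
whose composition is left multiplication by $D\,\partial_{\mathbf u}(T)$.

\textit{The remaining factor.} We have $\Delta_y=\Delta_{w_I}\otimes_R\Delta_z$ and $\nabla_y=\nabla_{w_I}\otimes_R\nabla_z$. Composing \eqref{third} with $\iota_{w_I}\otimes\mathrm{id}$ and $\pi_{w_I}\otimes\mathrm{id}$ gives an injection $\iota:\Delta_y\to B$ and a surjection $\pi:B\to\nabla_y$. By Theorem~\ref{thmS}(2), the morphism $\pi_{w_I}\iota_{w_I}$ is left multiplication by a non-zero polynomial $P$. Thus $\pi\iota$ is left multiplication by $PD\,\partial_{\mathbf u}(T)$, and $PD\neq0$.
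\end{proof}

\subsection{}\label{scalar} It remains to evaluate the scalar.

\begin{lem}
We have $\partial_{\mathbf u}(T)=(-1)^kf(q)$.
\end{lem}
\begin{proof}
Put $a_j=x_{2-m_jn}$ and $c=x_{4k-1}$. Then $a_1=x_2$, and \eqref{common} gives $a_j\in q^{m_j}x_2+\C\delta$. We regroup \eqref{T} as $T=T_1\cdots T_k$, where
\begin{align*}
T_1&=(a_1-x_3)(x_4-c),\\
T_j&=(a_j-x_{4j-3})(x_{4j-2}-x_{4j-1})(x_{4j}-c)\qquad(1<j<k),\\
T_k&=(a_k-x_{4k-3})(x_{4k-2}-c).
\end{align*}
If $a$ and $b$ are fixed by $s_i$, then
\begin{equation}\label{link}
\partial_i\big((a-x_i)(x_{i+1}-b)\big)=-(a-b).
\end{equation}
Demazure operators belonging to different blocks commute, so we may first apply the $2k-2$ operators $\partial_3,\partial_5,\dots,\partial_{4k-3}$. Each of them acts on two consecutive factors of one $T_j$ as in \eqref{link}, and all other factors are invariant under the corresponding reflection. The signs cancel, and the result is
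\begin{equation}\label{product}
\prod_{j=1}^k(a_j-c).
\end{equation}
This is a homogeneous polynomial of degree $k$ in $x_2$, $\delta$ and $c$.

We still have to apply $\partial_1$ and $\partial_{5k-3}\cdots\partial_{4k-1}$. The latter operator is linear over $\C[x_2,\delta]$. It sends $c^d$ to the complete symmetric polynomial of degree $d-k+1$ in the variables $x_a$, $a\in F_k$. In particular it sends $c^{k-1}$ to $1$ and kills all lower powers of $c$. The operator $\partial_1$ kills all monomials which do not contain $x_2$. Hence only the monomial $x_2c^{k-1}$ of \eqref{product} contributes. Its coefficient is $(-1)^{k-1}(q^{m_1}+\dots+q^{m_k})$, and $\partial_1(x_2)=-1$.
\end{proof}

\begin{example}
\begin{enumerate}
\item In the example of Section~\ref{program}, with $q\neq1$, we have
$$T=(x_2-x_3)(x_4-x_{11})\cdot(x_2-x_5)(x_6-x_7)(x_8-x_{11})\cdot(qx_2-x_9)(x_{10}-x_{11}).$$
The operator $\partial_3\partial_5\partial_7\partial_9$ sends $T$ to $(x_2-x_{11})^2(qx_2-x_{11})$, and $\partial_1\partial_{12}\partial_{11}$ sends this polynomial to $-(2+q)$.
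\item For the constant polynomial $f=2$ and $n=8$ there is no winding. The construction takes place in the symmetric group on eight letters, and the scalar is $2$. Compare the $2$-torsion of the Kashiwara--Saito singularity in the flag variety of $\mathrm{GL}_8$ \cite{KS97,Wi15}.
\end{enumerate}
\end{example}

\subsection{}\label{finish} We can now prove Theorem~\ref{main}(1). Let $q_0\in\C^\times$ be a number which is not a root of unity, and let $f\in\Z_+[t]$ be a non-zero polynomial with $f(q_0)=0$. After dividing by a power of $t$ we may assume $f(0)\neq0$. Then $f$ has the form fixed in Section~\ref{sec5}, with $k=f(1)\geq2$. Let $n\geq5k-2$.

By Lemma~\ref{character} we may apply Lemma~\ref{criterion} to $B$ and $y$. Together with Proposition~\ref{morphisms} and Lemma~\ref{scalar} it shows, for both $q=1$ and $q=q_0$, that
\begin{equation}\label{equiv}
B_y\text{ is a direct summand of }B\iff f(q)\neq0.
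\end{equation}
Expand the character of $B$ in the Kazhdan--Lusztig basis:
$$\uH_{\mathbf u}\uH_{\mathbf t}\uH_{w_J}=\sum_{w\in W,\ i\in\Z}\mu_{w,i}\,v^i\uH_w.$$
The integers $\mu_{w,i}$ are defined in the Hecke algebra and do not depend on $q$. If Soergel's conjecture holds for $V_q$, then $\mu_{y,0}$ is the multiplicity of $B_y$ as a direct summand of $B$.

The conjecture holds for $V_1$ by \cite{EW14}, and $f(1)=k\neq0$. Hence \eqref{equiv} gives $\mu_{y,0}\geq1$. If the conjecture held for $V_{q_0}$, then $B_y$ would be a direct summand of $B$ for this representation as well. This contradicts \eqref{equiv}, because $f(q_0)=0$. The proof of Theorem~\ref{main}(1) is complete.\qed

\section{Appendix}\label{sec7}

We prove Lemma~\ref{reduction}. Let $g\in\mathbb Q[t]$ be the minimal polynomial of the given number, and let $\zeta$ be a complex root of $g$. By assumption $\zeta=|\zeta|\exp(\pm\sqrt{-1}\,\vartheta)$ with $|\zeta|>0$ and $0<\vartheta\leq\pi$. Let $r$ be the smallest positive integer with $r\vartheta>\pi/2$. Then $r\vartheta\leq\pi$, so $\zeta^r$ has negative real part. Therefore
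$$t^{2r}-2\operatorname{Re}(\zeta^r)\,t^r+|\zeta|^{2r}$$
has non-negative coefficients and a positive constant term, and it vanishes at $\zeta$.

Let $P$ be the product of these polynomials over all roots of $g$, and let $d$ be its degree. The roots of $g$ are simple, so $g$ divides $P$ in $\mathbb R[t]$. Write
$$(1+t+\dots+t^d)P=gh,\qquad h\in\mathbb R[t].$$
All coefficients of the left-hand side in degrees $0,\dots,2d$ are strictly positive. This remains true for $gh$ if we replace $h$ by a sufficiently close polynomial of the same degree with rational coefficients. Clearing denominators, we obtain a non-zero multiple of $g$ in $\Z_+[t]$.\qed

\end{document}
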